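\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\theoremstyle{remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}
\title[The $S$-adic Pisot conjecture]{Isomorphic extensions and the metric
$S$-adic Pisot conjecture}
\author{Claude}
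\date{Autonomous unpublished manuscript}

\begin{abstract}
An $S$-adic system is the subshift generated by a sequence of substitutions. We
ask when the incidence matrices alone force such a system to be an isomorphic
extension of its maximal equicontinuous factor. Using a rigidity theorem for
lattice paths, we show that the extension is isomorphic, and even regular almost
one-to-one, whenever the matrices are nonsingular and contract summably from a set
of times of positive upper Banach density. This proves the metric form of the
$S$-adic Pisot conjecture of Berth\'e, Steiner and Thuswaldner, on every alphabet
and with an exceptional set which depends only on the matrices: if the second
Lyapunov exponent is negative then, for almost every sequence of matrices,
\emph{every} choice of substitutions yields a system with discrete spectrum.
\end{abstract}

\maketitle

\section{Introduction}

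All dynamical systems $(X,T)$ in this paper consist of a homeomorphism $T$ of a
compact metric space $X$. We use freely the standard facts on minimality, unique
ergodicity, discrete spectrum, the maximal equicontinuous factor and Banach
density; see \cite{Fur,Gl}.

An ergodic system with discrete spectrum is modeled by a minimal group rotation.
The models that one meets in practice are often symbolic extensions of this
rotation, and the following terms describe how close to it they are.

\begin{defn}
Let $\pi:X\to Z$ be a factor map between minimal systems, where $X$ carries a
unique invariant measure $\mu$. The extension is \emph{isomorphic} if $\pi$ is a
measure-theoretic isomorphism. It is \emph{almost 1-1} if some fiber of $\pi$ is a
single point, and it is a \emph{regular} almost 1-1 extension if $\mu$-almost
every point is alone in its fiber.
\end{defn}

Downarowicz and Glasner \cite[Theorem 2.1]{DG} proved that a minimal system is an
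isomorphic extension of its maximal equicontinuous factor exactly when it is
\emph{mean equicontinuous}, that is, when nearby points have orbits which are close
on average. They divided isomorphic extensions into three nonempty classes: the
regular ones, the remaining almost 1-1 ones, and those which are not almost 1-1.
Their theory leaves open how to recognize an isomorphic extension from the data
that define a system. The best known instance of this problem concerns
substitutions.

\medskip
Fix $d\ge2$ and the alphabet $\Acal=\{1,\dots,d\}$. For a word $w$, the column
vector $\ab(w)\in\Z^d$ counts the occurrences of each letter; we put
$\be_a=\ab(a)$. A \emph{substitution} $\sigma$ assigns a nonempty word to each
letter and acts on words and sequences by concatenation. Its \emph{incidence
matrix} $M_\sigma$ has the columns $\ab(\sigma(a))$. We let $\Mcal$ be the set of
nonsingular $d\times d$ matrices with nonnegative integer entries, and $\Scal$ the
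set of substitutions with $M_\sigma\in\Mcal$. Column vectors carry the $\ell^1$
norm, so the operator norm $\|M_\sigma\|$ is the maximal length of a word
$\sigma(a)$. A vector or a matrix is \emph{positive} if all its entries are. A
vector is \emph{irrational} if its entries are linearly independent over $\Q$;
equivalently, it lies in no proper rational subspace.

\begin{defn}
For a \emph{directive sequence} $\omega=(\sigma_n)_{n\ge0}\in\Scal^\N$ write
$M_n=M_{\sigma_n}$ and
$$
\sigma_{[n,k)}=\sigma_n\circ\dots\circ\sigma_{k-1},\qquad
M_{[n,k)}=M_n\cdots M_{k-1}
$$
(the identity if $k=n$). Let $\Lcal_n$ be the set of subwords of the words
$\sigma_{[n,k)}(a)$, $k\ge n$, $a\in\Acal$, and let $X_n\subset\Acal^\Z$ consist
of the sequences all of whose subwords are in $\Lcal_n$. The \emph{$S$-adic system}
of $\omega$ is $X_\omega=X_0$, with the shift $T$.
\end{defn}

All our directive sequences will be \emph{primitive}: for each $n$ some
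$M_{[n,k)}$ is positive. Then each $X_n$ is minimal and has the language $\Lcal_n$
(see \cite{BD}). The shift on directive sequences is denoted by $\Sigma$.

The Pisot substitution conjecture, which grew out of the work of Rauzy \cite{R},
concerns constant directive sequences. It asserts that $X_\omega$ has discrete
spectrum when the characteristic polynomial of the matrix is the minimal
polynomial of a Pisot number. It was proved for two letters in \cite{BDi,HS} and
for $\beta$-substitutions in \cite{Ba}; see the survey \cite{ABBLS}. Only rotations
with algebraic parameters can be modeled in this way. To reach typical rotations
one lets the substitution vary, as the partial quotients of a continued fraction
do, and one replaces eigenvalues by Lyapunov exponents.

\begin{defn}
A $\Sigma$-invariant probability measure $\nu$ on $\Mcal^\N$ or on $\Scal^\N$ is
\emph{admissible} if it is ergodic, $\int\log\|M_0\|\,d\nu<\infty$, and some
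$M_{[0,n)}$ is positive with positive probability. Its \emph{Lyapunov exponents}
are the almost sure limits $\theta_j=\lim\frac1n\log s_j(M_{[0,n)})$, where
$s_1\ge s_2\ge\cdots$ are the singular values. It satisfies the \emph{Pisot
condition} \cite{BD} if $\theta_2<0$.\footnote{The limits exist by the
Furstenberg--Kesten theorem applied to exterior powers. The inequality
$\theta_1>0$, usually included in the condition, follows from admissibility.}
\end{defn}

Berth\'e, Steiner and Thuswaldner \cite{BST19,BST23} extended the Pisot conjecture
to this setting. In its metric form, their \emph{$S$-adic Pisot conjecture}
predicts a positive answer to the following question.

\begin{que}\label{q1}
Let $\nu$ be an admissible measure on $\Scal^\N$ satisfying the Pisot condition.
Does $X_\omega$ have discrete spectrum for $\nu$-almost every $\omega$?
\end{que}

In \cite{BST19} discrete spectrum is derived from a geometric coincidence
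condition, which is then verified for almost all Arnoux--Rauzy and Brun systems on
three letters. In \cite{BST23} it is obtained on any alphabet, provided the family
contains a suitable periodic directive sequence already known to have discrete
spectrum, or else after accelerating the matrices and choosing special
substitutions. Parallel results are in \cite{FN}; see also the recent preprint
\cite{Til} on $S$-adic tilings of the line. The criteria of \cite{BST19,BST23}
depend on the order of the letters in the words $\sigma_n(a)$, whereas the Pisot
condition does not see this order. This suggests a stronger question. (Sequences
of substitutions sharing one Pisot matrix were studied in \cite{AMS}.)

\begin{que}\label{q2}
Is there a condition on an individual sequence of matrices, satisfied almost
surely under the Pisot condition, which makes $X_\omega$ an isomorphic extension
of a rotation for \emph{every} directive sequence $\omega$ with these matrices?
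\end{que}

Our condition is expressed in terms of the following notion.

\begin{defn}
Let $(M_n)\in\Mcal^\N$ and $C\in\N$, $C\ge1$. We call $n$ a \emph{$C$-Pisot time}
if $M_{[n,n+C)}$ is positive and there is a probability vector $p_n$ such that
\begin{equation}\label{pt}
\sum_{k\ge n}\Delta(n,k)\,\|M_k\|\le C,\quad\text{where}\quad
\Delta(n,k)=\max_{a\in\Acal}\dist\bigl(M_{[n,k)}\be_a,\R p_n\bigr).
\end{equation}
\end{defn}

We answer both questions positively. Section 2 contains the algebraic part of the
argument (Theorem \ref{rigid}). In Section 3 we prove the main result (Theorem
\ref{main}): if the $C$-Pisot times have positive upper Banach density, then every
$X_\omega$ with the given matrices is a regular almost 1-1 extension of an explicit
rotation. In Section 4 we deduce the metric $S$-adic Pisot conjecture (Theorem
\ref{metric}) and prove a converse (Theorem \ref{converse}). The last section
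treats Rauzy fractals and some examples.

\section{Bundles of lattice paths are rigid}

Let $\Gamma$ be the directed graph with vertex set $\Z^d$ and with an edge $(x,a)$
from $x$ to $x+\be_a$, for each $x\in\Z^d$ and $a\in\Acal$. All paths are
directed. A positive row vector $\ell$ assigns the \emph{height} $\ell x$ to a
vertex $x$, and the open interval
$$
I(e)=(\ell x,\ \ell x+\ell\be_a)
$$
to an edge $e=(x,a)$. The edge \emph{crosses} $t$ if $t\in I(e)$, and a path
crosses $t$ if one of its edges does. We write $\Gamma(t)$ for the set of edges
crossing $t$. For a finite set $F$ of edges we put $I(F)=\bigcap_{e\in F}I(e)$.

\begin{defn}
Let $\Fcal$ be a family of $r$-element sets of edges, invariant under translations
by $\Z^d$, with $I(F)\ne\emptyset$ for all $F\in\Fcal$. Let $F\in\Fcal$ and
$v\in\Z^d$, $\ell v>0$. A \emph{bundle from $F$ to $F+v$} is a collection of $r$
finite paths such that
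\begin{itemize}
\item their first edges form the set $F$ and their last edges form $F+v$;
\item whenever all of them cross a height $s\notin\ell\Z^d$, the $r$ crossing edges
form a member of $\Fcal$.
\end{itemize}
\end{defn}

\begin{thm}\label{rigid}
Let $\ell$ be irrational. Suppose that, for some $F\in\Fcal$ and some linearly
independent $v_1,\dots,v_d\in\Z^d$, there is a bundle from $F$ to each $F+v_j$.
Let $t\notin\ell\Z^d$, and let $\psi:\Gamma(t)\to\Q$ have sum zero on every member
of $\Fcal$ contained in $\Gamma(t)$. Then $\psi$ is constant.
\end{thm}

\begin{proof}
Let $\Lambda=\Q[z_1^{\pm1},\dots,z_d^{\pm1}]$, with monomials $z^x$, $x\in\Z^d$. A
\emph{chain} is a finite rational combination of edges. We identify finite sets of
edges, and paths, with the sums of their edges. Letting $z^x$ act as translation
by $x$, we make the chains a free $\Lambda$-module with the basis
$(0,1),\dots,(0,d)$. The boundary map $\partial(x,a)=z^{x+\be_a}-z^x$ is
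$\Lambda$-linear and nonzero. Hence its kernel, the module of \emph{cycles}, has
rank $d-1$.

Let $V$ be the space of functions $g:\Z^d\to\Q$ such that $\ell$ is bounded on the
support of $g$. It is a $\Lambda$-module under $(z^xg)(y)=g(y+x)$. We claim that
\begin{equation}\label{tf}
Q\in\Lambda\setminus\{0\},\ g\in V\setminus\{0\}\ \implies\ Qg\ne0 .
\end{equation}
Since $\ell$ is irrational, one exponent $x_0$ of $Q=\sum Q_xz^x$ is lower than
all the others, by at least some $\delta>0$. Choose $y$ in the support of $g$ whose
height differs from the supremum of the heights on this support by less than
$\delta$. Then $(Qg)(y-x_0)=Q_{x_0}g(y)\ne0$, which proves \eqref{tf}.

Extend $\psi$ by zero to all edges, and then linearly to chains. For a chain
$\gamma$ put $\widehat\gamma(y)=\psi(z^y\gamma)$. The map
$\gamma\mapsto\widehat\gamma$ is $\Lambda$-linear, with values in $V$. Only the
edges of $\gamma$ which cross the height $s(y)=t-\ell y\notin\ell\Z^d$ contribute
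to $\widehat\gamma(y)$.

Write $I(F)=(\alpha,\beta)$. By the assumption on $\psi$ we have $\widehat F(y)=0$
when $\alpha<s(y)<\beta$. Thus $\widehat F=g+g'$, where $g\in V$ is supported on
$\{s(y)<\alpha\}$ and $g'\in V$ is supported on $\{s(y)>\beta\}$.

Let $B$ be the sum of the paths of a bundle from $F$ to $F+v$. A height below
$\alpha$ can be crossed only by first edges of these paths, and a height above
$\beta+\ell v$ only by last edges. At a height $s(y)$ between these two, the
crossing edges form a member of $\Fcal$, so that $\widehat B(y)=0$. Therefore
$\widehat B=g+z^vg'$. Remove the last edges, that is, put $\gamma=B-z^vF$. With
$A=\sum_{(x,a)\in F}z^x$ we get
\begin{equation}\label{two}
\widehat\gamma=(1-z^v)\,g,\qquad \partial\gamma=(z^v-1)\,A .
\end{equation}
Moreover, evaluating the $d$ coordinates of $\gamma$ at $z=(1,\dots,1)$ gives the
sum of the displacements of the $r$ shortened paths, which is $rv$.

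Let $\gamma_1,\dots,\gamma_d$ be the chains obtained in this way from
$v_1,\dots,v_d$. They are independent over $\Lambda$, because their determinant
takes the value $r^d\det(v_1,\dots,v_d)\ne0$ at $z=(1,\dots,1)$. Hence the $d-1$
chains
$$
\zeta_j=(z^{v_1}-1)\gamma_j-(z^{v_j}-1)\gamma_1\qquad(j=2,\dots,d)
$$
are independent as well. As $g$ and $A$ do not depend on $j$, \eqref{two} gives
$\partial\zeta_j=0$ and $\widehat{\zeta_j}=0$. The cycles have rank $d-1$, so for
every cycle $\zeta$ there is a nonzero $Q\in\Lambda$ such that $Q\zeta$ is a
$\Lambda$-combination of the $\zeta_j$. Then $Q\widehat\zeta=0$, and
$\widehat\zeta=0$ by \eqref{tf}. Thus $\psi$ vanishes on all cycles.

Finally, let $e,e'\in\Gamma(t)$. Choose a vertex which is coordinatewise below
both edges and another which is coordinatewise above both. Join them by a path
through $e$ and by a path through $e'$. Each of these paths crosses $t$ only once,
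and their difference is a cycle. Hence $\psi(e)=\psi(e')$.
\end{proof}

\section{Frequent Pisot times make the extension regular}

\begin{thm}\label{main}
Let $(M_n)\in\Mcal^\N$, and suppose that for some $C$ the set of $C$-Pisot times
has positive upper Banach density. Then the normalized columns of $M_{[0,n)}$
converge to an irrational probability vector $p$, and for every directive sequence
$\omega=(\sigma_n)$ with $M_{\sigma_n}=M_n$ the following hold.
\begin{enumerate}
\item $(X_\omega,T)$ is strictly ergodic and is a regular almost 1-1 extension of
its maximal equicontinuous factor. In particular, it is mean equicontinuous and
has discrete spectrum.
\item Its eigenvalues are the numbers $\exp(2\pi i\alpha)$, with $\alpha$ in the
group
$$
E=\bigl\{qM_{[0,n)}^{-1}\,p:\ n\ge0,\ q\text{ an integer row vector}\bigr\}.
$$
\end{enumerate}
\end{thm}

\begin{rems}
\begin{enumerate}
\item[a.] The group $E$ depends only on the matrices. Thus all the systems
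$X_\omega$ are models of one rotation, and they all belong to the first of the
three classes of \cite{DG}.
\item[b.] We assume no coincidence condition, and neither unimodularity nor
recurrence of $\omega$. Nonsingularity cannot be omitted. The Thue--Morse
substitution has a positive matrix of rank one, so \eqref{pt} holds at all times,
but its spectrum is not discrete.
\item[c.] The action of substitutions on lattice paths goes back to \cite{AI}. The
cliques and ranks used below are nonstationary versions of the overlaps of
\cite{So} and of the coincidence rank of \cite{BK}; see also \cite{IR}. Our way of
counting classes with maximal cliques is familiar from the road coloring problem
\cite{Ka,Tr}. The idea of propagating coincidences by repeating one block at
balanced levels is used in \cite{BST19,BST23}. The new points are that Theorem
\ref{rigid} produces the coincidences, and that it can be applied to a stationary
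limit of an arbitrary $\omega$.
\end{enumerate}
\end{rems}

\begin{proof}[Proof of the theorem]
The plan is as follows. By averaging along the Pisot times we pass from $\omega$ to
a stationary two-sided sequence $\eta$. For $\eta$, the largest sets of edges whose
images never meet supply both the bundles and the function $\psi$ of Theorem
\ref{rigid}, and that theorem forces these sets to be singletons. Every block of
$\eta$ occurs in $\omega$ infinitely often. Each occurrence of a suitable block
makes points in a common fiber of an explicit rotation factor agree on a fixed
proportion of the remaining coordinates.

We fix $C$ and speak simply of Pisot times. For a Pisot time $n$ we write
$|v|_n=\dist(v,\R p_n)$. The first lemma applies to any directive sequence.

\begin{lem}\label{est}
There is a constant $K=K(C,d)$ such that the following hold at every Pisot time
$n$.
\begin{enumerate}
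\item[(a)] The normalized columns of $M_{[n,k)}$ tend to $p_n$ as $k\to\infty$,
and $p_n$ is irrational. If $n'>n$ is another Pisot time, then $M_{[n,n')}p_{n'}$
is a multiple of $p_n$.
\item[(b)] $\|M_{n+j}\|$ is bounded in terms of $C$, $d$ and $j\ge0$.
\item[(c)] $\|v\|\le K\bigl(|v|_n+|\ell v|/\|\ell\|_\infty\bigr)$ for every
$v\in\R^d$ and every positive row vector $\ell$.
\item[(d)] $|\ab(w)|_n\le C$ if $w$ is a prefix of some $\sigma_{[n,k)}(a)$, and
$|\ab(w)|_n\le2C$ if $w\in\Lcal_n$.
\item[(e)] If $(n,k]$ contains $N$ Pisot times, then
$\Delta(n,k)\le C\,2^{-\lfloor N/2C\rfloor}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The columns are nonnegative, have norm at least $1$, and their distance from
$\R p_n$ tends to $0$. This gives the convergence, and with it the last assertion.
If $qp_n=0$ for an integer row $q$, then the entries of the integer row
$qM_{[n,k)}$ are at most $\|q\|_\infty\Delta(n,k)$ in modulus. They vanish for
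large $k$, so $q=0$.

(b) Put $L=\|M_{[n,k)}\|$ and $\Delta=\Delta(n,k)$. Write each column of
$M_{[n,k)}$ as a multiple of $p_n$ plus a vector of norm at most $\Delta$, and
expand the determinant:
$$
1\le|\det M_{[n,k)}|\le\Delta^d+d(L+\Delta)\Delta^{d-1}.
$$
So $\Delta$ has a positive lower bound depending only on $L$ and $d$, and
\eqref{pt} bounds $\|M_k\|$ in terms of $L$, $C$ and $d$. Now use induction on
$k\ge n$.

(c) By (b), $\|M_{[n,n+C)}\|\le K_0$ for some $K_0=K_0(C,d)$. As this integer
matrix is positive, (a) shows that the entries of $p_n$ are at least $1/K_0$. Hence
$\ell p_n\ge\|\ell\|_\infty/K_0$. If $v=sp_n+v'$ with $\|v'\|=|v|_n$, it follows
that $|s|\le K_0(|\ell v|/\|\ell\|_\infty+|v|_n)$. Take $K=K_0+1$.

(d) For $k=n$ use $\Delta(n,n)\le C$. For $k>n$, a prefix of $\sigma_{[n,k)}(a)$
has the form
$$
\sigma_{[n,k-1)}(w_{k-1})\cdots\sigma_{[n,n+1)}(w_{n+1})\,w_n,
$$
where $w_j$ is a prefix of the image of a letter under $\sigma_j$. Since $w_j$ has
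length at most $\|M_j\|$, the first bound follows from \eqref{pt}. Every subword is
a difference of two prefixes.

(e) By (a), $\Delta(n,k)\le\Delta(n,n')\Delta(n',k)$ for every Pisot time
$n'\in(n,k]$. By \eqref{pt}, one of the first $2C$ Pisot times $n'>n$ has
$\Delta(n,n')\le\frac12$. Repeat this $\lfloor N/2C\rfloor$ times, and bound the
last factor by $C$.
\end{proof}

The assertion about $p$ follows from (a): for any Pisot time $n$, the vector $p$ is
the normalization of $M_{[0,n)}p_n$. From now on we put $\rho=K(2C+2)$.

\medskip\noindent
\emph{Two-sided sequences.}
Let $Y=(\Scal\cup\{\infty\})^\Z$, where $\Scal\cup\{\infty\}$ is the one-point
compactification of the countable discrete set $\Scal$. Let $P\subset Y$ consist of
the sequences whose terms with nonnegative indices lie in $\Scal$ and have $0$ as a
Pisot time. The set $P$ is closed. Indeed, by Lemma \ref{est}(b) each of these
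terms ranges over a finite set, the probability vectors form a compact set, and the
partial sums in \eqref{pt} pass to the limit.

Let $Y_\infty$ be the invariant Borel set of those $\eta\in Y$ for which
$\Sigma^n\eta\in P$ for infinitely many positive and infinitely many negative $n$.
Such an $\eta$ lies in $\Scal^\Z$. Until the end of the proof of Lemma \ref{coal},
the symbols $\sigma_n$, $M_n$, $\Lcal_n$ refer to a sequence $\eta\in Y_\infty$.

The past of $\eta$ contains infinitely many disjoint positive blocks $M_{[m,m+C)}$,
taken from a finite set. Such blocks contract Hilbert's projective metric
uniformly, and the other matrices do not expand it \cite{Bi}. So, for each $n$, the
cones $\{hM_{[m,n)}:h\text{ a positive row}\}$ shrink to one positive ray as
$m\to-\infty$. We choose $\ell_n$ on this ray in such a way that
$$
\|\ell_0\|_\infty=1,\qquad \ell_{n+1}=\ell_nM_n\quad(n\in\Z).
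$$
No matrix of $\Mcal$ decreases the sum of the entries of a positive row, and a
positive matrix at least doubles it. Hence $\|\ell_n\|_\infty\to0$ as
$n\to-\infty$, and $\|\ell_n\|_\infty\to\infty$ as $n\to+\infty$.

The vector $\ell_0$ is irrational. For if $\ell_0v=0$ with $v\in\Z^d$, and $m<0$ is
a Pisot time, then $\ell_mM_{[m,0)}v=0$, and Lemma \ref{est}(c) gives
$\|M_{[m,0)}v\|\le K\Delta(m,0)\|v\|$. By Lemma \ref{est}(e) this integer vector is
zero for a suitable $m$, so $v=0$.

Let $\Gamma_n$, the graph of \emph{level} $n$, be a copy of $\Gamma$ with heights
given by $\ell_n$. For $m\le n$ and an edge $e=(x,a)$ of level $n$, let
$\sigma_{[m,n)}(e)$ be the path of level $m$ which starts at $M_{[m,n)}x$ and
spells the word $\sigma_{[m,n)}(a)$. The intervals of its edges subdivide $I(e)$.
Call $t$ \emph{generic} if it is not the height of a vertex of any level; this
excludes countably many numbers. For generic $t$ and $e\in\Gamma_n(t)$, let
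$\varphi_m^t(e)$ be the edge of $\sigma_{[m,n)}(e)$ which crosses $t$.

Two edges $e,e'$ of level $n$ \emph{coalesce} if $\sigma_{[m,n)}(e)$ and
$\sigma_{[m,n)}(e')$ have a common edge for some $m\le n$. A \emph{clique} is a
nonempty finite set $F$ of edges of one level, with $I(F)\ne\emptyset$, in which no
two distinct edges coalesce. Translates of cliques are cliques. If $F$ is a clique
of level $n$, and we select one edge from each path $\sigma_{[m,n)}(e)$, $e\in F$,
so that all selected edges cross a common height, then we obtain a clique of the
same cardinality. So the \emph{rank} $r_n(\eta)$, defined as the supremum of the
cardinalities of cliques of level $n$, satisfies
\begin{equation}\label{mono}
r_{n+1}(\eta)\le r_n(\eta),\qquad r_n(\eta)=r_0(\Sigma^n\eta).
\end{equation}
It is a Borel function of $\eta$, as there are countably many finite sets of edges.

Suppose that $m\le n$, that $m$ is a Pisot time, and that $e=(x,a)$, $e'=(x',a')$
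are edges of level $n$. Let $(y,b)$ and $(y',b')$ be edges of $\sigma_{[m,n)}(e)$
and $\sigma_{[m,n)}(e')$, respectively, which cross a common height. Then
\begin{equation}\label{tube}
\Delta(m,n)\,\|x-x'\|\le1\ \implies\ \|y-y'\|\le\rho .
\end{equation}
Indeed, $|y-y'|_m\le1+2C$ by Lemma \ref{est}(d), while
$|\ell_m(y-y')|\le\|\ell_m\|_\infty$, and Lemma \ref{est}(c) applies. Letting
$m\to-\infty$ along Pisot times, we see from \eqref{tube} and Lemma \ref{est}(e)
that all ranks are bounded by $d(2\rho+1)^d$.

\begin{lem}\label{baire}
Let $\eta\in Y_\infty$. There is a residual set of generic $t\in\R$ with the
following property: every nonempty finite subset of $\Gamma_0(t)$ is mapped by
$\varphi^t_m$ onto a clique, for all sufficiently negative $m$.
\end{lem}

\begin{proof}
Fix two edges $e,e'$ of level $0$. Let $W(e,e')$ be the union of the complement of
the closure of $I(e)\cap I(e')$ and of all the sets $I(f)\cap I(f')$, where $f$ and
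$f'$ are edges of $\sigma_{[m,0)}(e)$ and $\sigma_{[m,0)}(e')$, for some $m\le0$,
which either are equal or do not coalesce. This set is open.

It is also dense. Let $J\subset I(e)\cap I(e')$ be an open interval. Since
$\|\ell_m\|_\infty\to0$, we can find $m$ and edges $f,f'$ of these two paths which
cross a common height and have $I(f)\subset J$. If they do not coalesce, then
$W(e,e')$ meets $J$. If they do, then the interval of a common edge of their images
is contained in $W(e,e')\cap J$.

Now take a generic $t$ lying in all the sets $W(e,e')$. For $e,e'\in\Gamma_0(t)$
there is an $m$ such that $\varphi^t_m(e)$ and $\varphi^t_m(e')$ are equal or do
not coalesce. Both alternatives persist when $m$ decreases.
\end{proof}

We call $\eta\in Y_\infty$ \emph{coalescent} if $r_n(\eta)=1$ for all $n\in\Z$.

\begin{lem}\label{coal}
Let $\nu$ be a $\Sigma$-invariant probability measure on $Y$. Then $\nu$-almost
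every $\eta\in P$ is coalescent.
\end{lem}

\begin{proof}
By Poincar\'e recurrence, almost every point of $P$ is in $Y_\infty$. By
\eqref{mono} and the invariance of $\nu$, for almost every $\eta\in Y_\infty$ the
rank $r_n(\eta)$ has one value $r$ for all $n\in\Z$. Further, $P\cap Y_\infty$ is
the union of the countably many Borel sets
$$
P(F,j)=\{\eta\in P\cap Y_\infty:\ F\text{ is a clique of level }0,\
\#F=r_0(\eta),\ |I(F)|\ge1/j\},
$$
and almost every point of $P(F,j)$ returns to this set at infinitely many positive
times. Fix $\eta\in P(F,j)$ with constant rank $r$ and with infinitely many
returns. Let $\Fcal$ be the family of all $r$-element cliques of level $0$. We will
apply Theorem \ref{rigid} to $\Fcal$ and $\ell_0$.

First we find the bundles. Let $n>0$ be a return time. Regarded at level $n$, the
set $F$ is an $r$-element clique, and its interval $J_n$ has length at least
$\|\ell_n\|_\infty/j$, which tends to infinity with $n$. Consider the $r$ paths
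$\sigma_{[0,n)}(e)$, $e\in F$. At each height in $J_n\setminus\ell_0\Z^d$ their
edges form a member of $\Fcal$. Since $\Delta(0,n)\to0$, \eqref{tube} shows that
for large $n$ these members belong to a fixed finite collection of, say, $N$
translation classes.

Choose $N+1$ generic heights in $J_n$, at mutual distances at least
$|J_n|/(2N+2)$. Two of them carry cliques of the same class. Between these two
cliques our paths form a bundle, from some $F'_n$ to $F'_n+v_n$, and
$\ell_0v_n\to\infty$. Passing to a subsequence and translating, we may assume that
$F'_n=F'$ does not depend on $n$. The vector $rv_n$ is the sum of the
displacements of the $r$ paths of the bundle with their last edges removed. These
paths spell words of $\Lcal_0$, so $|v_n|_0\le2C$ by Lemma \ref{est}(d). Hence
$v_n/\|v_n\|\to p_0$. The linear span of the $v_n$ is thus a rational subspace
containing the irrational vector $p_0$, and so $d$ of the $v_n$ are linearly
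independent.

Next we find $\psi$. Take $t$ as in Lemma \ref{baire}. Declare
$e,e'\in\Gamma_0(t)$ equivalent if $\varphi^t_m(e)=\varphi^t_m(e')$ for some $m$.
There are at most $r$ classes, because $r+1$ inequivalent edges would be mapped
onto a clique with $r+1$ elements. The edges of a clique are pairwise
inequivalent. Therefore each member of $\Fcal$ contained in $\Gamma_0(t)$ meets
every class exactly once. Such members exist, since $\ell_0\Z^d$ is dense in $\R$.
So there are exactly $r$ classes.

Let $\psi$ equal $r-1$ on one class and $-1$ on the others. Its sum over each
member of $\Fcal$ contained in $\Gamma_0(t)$ is zero. By Theorem \ref{rigid},
$\psi$ is constant, which means that $r=1$.
\end{proof}

\noindent
\emph{A coalescent limit of $\omega$.}
We return to the given sequence $\omega$, to which $\sigma_n$, $M_n$, $\Lcal_n$
refer again. We regard it as a point of $Y$ by putting $\infty$ at all negative
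indices. Let $D_C$ be its set of Pisot times. Choose intervals $J_i\subset\N$, with
$\#J_i\to\infty$, along which $D_C$ has positive density and the weak limits
$$
\nu=\lim_i\frac1{\#J_i}\sum_{n\in J_i}\delta_{\Sigma^n\omega},\qquad
\nu'=\lim_i\frac1{\#J_i}\sum_{n\in J_i\cap D_C}\delta_{\Sigma^n\omega}
$$
exist. Then $\nu$ is an invariant probability measure. The measure $\nu'$ is
nonzero, satisfies $\nu'\le\nu$, and is carried by the closed set $P$. By Lemma
\ref{coal}, the support of $\nu'$ contains a coalescent sequence $\eta$. Hence
there are Pisot times $n_1<n_2<\cdots$ of $\omega$ with
\begin{equation}\label{lim}
\Sigma^{n_k}\omega\to\eta .
\end{equation}

\medskip\noindent
\emph{The rotation factor.}
The sequence $\omega$ is primitive, so $X=X_\omega$ is minimal. It is not periodic,
since the letter frequencies of the words $\sigma_{[0,n)}(a)$ tend to the
irrational vector $p$. Put
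$$
h_n=(1,\dots,1)M_{[0,n)},\qquad u_n=M_{[0,n)}^{-1}\,p .
$$
Then $h_n\be_a$ is the length of $\sigma_{[0,n)}(a)$, we have $h_nu_n=1$, and at
Pisot times $u_n$ is a multiple of $p_n$.

By compactness, each $x\in X$ can be written as
\begin{equation}\label{rep}
x=T^{j}\sigma_{[0,n)}(x'),\qquad x'\in X_n,\quad 0\le j<h_n\be_{x'_0}.
\end{equation}
By the recognizability theorem \cite[Theorem 3.1]{BSTY}, a nonperiodic sequence has
at most one such representation under a substitution with a nonsingular matrix,
even if $x'$ is allowed to range over $\Acal^\Z$. Consequently $j_n(x)=j$ and
$a_n(x)=x'_0$ are well-defined continuous functions of $x$, and the decompositions
of $x$ into blocks $\sigma_{[0,n)}(a)$, for different $n$, are nested. Let
$b_n(x)=\be_{a_n(x)}$ if the coordinate $0$ is the last one in its block, and let
$b_n(x)=0$ otherwise. Then
\begin{equation}\label{cob}
j_n\circ T-j_n=1-h_nb_n .
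\end{equation}

Let $n$ be a Pisot time. The sum $\sum_{i=0}^{N-1}b_n(T^ix)$ equals $\ab(w)$ for
some $w\in\Lcal_n$. The vector $v=\ab(w)-Nu_n$ satisfies $|v|_n\le2C$, and
$|h_nv|\le\|h_n\|_\infty$ by \eqref{cob}. Thus $\|v\|\le\rho$ by Lemma
\ref{est}(c). The Gottschalk--Hedlund theorem \cite{GH} states that a continuous
function with bounded ergodic sums on a minimal system is a continuous coboundary.
It provides a continuous map $\Phi_n:X\to\R^d$ with
$$
\Phi_n\circ T-\Phi_n=b_n-u_n .
$$
By \eqref{cob} the function $h_n\Phi_n+j_n$ is invariant. Using minimality we
conclude that, for all $x,y\in X$,
\begin{equation}\label{osc}
\|\Phi_n(y)-\Phi_n(x)\|\le\rho,\qquad
h_n\bigl(\Phi_n(y)-\Phi_n(x)\bigr)=j_n(x)-j_n(y).
\end{equation}

Define $\pi:X\to(\R^d/\Z^d)^\N$ by $\pi=(\Phi_{n_k}\bmod\Z^d)_k$. It intertwines
$T$ with the translation by $(-u_{n_k})_k$. Hence $Z=\pi(X)$ is a minimal rotation,
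and its eigenvalues correspond to the group generated by the entries of the vectors
$u_{n_k}$. As $u_n=M_nu_{n+1}$, this group is $E$.

\medskip\noindent
\emph{Almost all fibers are trivial.}
Let $G$ be the finite set of edges $(x,b)$ with $\|x\|\le\rho$. We first work with
$\eta$ and its height vectors $\ell_m$, and we write $\eta_{[m,0)}$ for the
composition of its terms. For each letter $a$ choose $t_a\in I((0,a))$ in the
residual set of Lemma \ref{baire}. All cliques of $\eta$ are singletons. So, for
sufficiently negative $m$, the map $\varphi_m^{t_a}$ sends all the edges of $G$
which cross $t_a$ to one edge $f_a$ of the path $\eta_{[m,0)}((0,a))$. Since $t_a$
is generic and $\|\ell_m\|_\infty\to0$, we can fix $m<0$ such that, for every $a$
and every $e\in G$,
\begin{equation}\label{alt}
f_a\text{ is an edge of }\eta_{[m,0)}(e)\qquad\text{or}\qquad
\overline{I(f_a)}\cap\overline{I(e)}=\emptyset .
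\end{equation}
The first alternative does not involve heights. The second is a strict homogeneous
linear inequality in $\ell_m$, because $\ell_0=\ell_mM_{\eta_{[m,0)}}$.

Now give the graph of level $n$ for $\omega$ the heights $h_n$. By \eqref{lim} we
have $\sigma_{[n_k+m,n_k)}=\eta_{[m,0)}$ for large $k$. Also, the direction of
$h_{n_k+m}$ tends to that of $\ell_m$, since these vectors lie in the shrinking
cones which define $\ell_m$. So, for large $k$, \eqref{alt} remains valid when $e$
is regarded as an edge of level $n_k$ and $f_a$ as an edge of level $n_k+m$.
Moreover, there is a $\delta>0$ such that $|I(f_a)|\ge\delta\,h_{n_k}\be_a$ for all
$a$ and all large $k$. After thinning the sequence $(n_k)$ we may assume that all
this holds for every $k$, and that $n_{k+1}+m\ge n_k$. (We do not change $\pi$.)

Call a position $j$ in the word $\sigma_{[0,n_k)}(a)$ \emph{$k$-marked} if
$(j,j+1)\subset I(f_a)$, where positions are counted from $0$. Consider the closed
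set
$$
D=\{x\in X:\ \text{there is }y\in X\text{ with }\pi(y)=\pi(x),\ y_0\ne x_0\}.
$$
We claim that $x\notin D$ whenever, for some $k$, the coordinate $0$ is at a
$k$-marked position of its block. Let $n=n_k$, $a=a_n(x)$, $j=j_n(x)$, and suppose
that $\pi(y)=\pi(x)$. Then $q=\Phi_n(y)-\Phi_n(x)$ is in $\Z^d$. By \eqref{osc},
the edge $e=(q,a_n(y))$ belongs to $G$, and $h_nq+j_n(y)=j$. Thus the edge of
$\sigma_{[0,n)}(e)$ with the interval $(j,j+1)$ carries the letter $y_0$, while the
edge of $\sigma_{[0,n)}((0,a))$ with this interval carries $x_0$. In particular
$I(e)$ meets $I(f_a)$. By \eqref{alt}, $f_a$ is an edge of $\eta_{[m,0)}(e)$. So
both of our edges of level $0$ are the edge of $\sigma_{[0,n+m)}(f_a)$ with the
interval $(j,j+1)$, and $x_0=y_0$. This proves the claim.

In a block of level $n_k$, the positions which are not $k$-marked have proportion
at most $1-\delta$, and they form a union of blocks of level $n_{k-1}$. By
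induction, the positions which are not $i$-marked for any $i\le k$ have proportion
at most $(1-\delta)^k$. Hence every orbit visits $D$ with density zero, and
$\mu(D)=0$ for every invariant measure $\mu$ on $X$.

Every point outside $\bigcup_{i\in\Z}T^iD$ is alone in its fiber. Since each
invariant measure projects to the Haar measure of $Z$, it follows that $X$ is
uniquely ergodic and that $\pi$ is a regular almost 1-1 extension. In particular
$Z$ is the maximal equicontinuous factor, and $X$ has the same eigenvalues as $Z$.
Mean equicontinuity follows from \cite[Theorem 2.1]{DG}.
\end{proof}

\section{The metric $S$-adic Pisot conjecture holds}

\begin{thm}\label{metric}
Let $\nu$ be an admissible measure on $\Mcal^\N$ with $\theta_2<0$. Then
$\nu$-almost every sequence $(M_n)$ satisfies the hypothesis of Theorem \ref{main}.
Thus, for almost every $(M_n)$ and for every directive sequence $\omega$ with these
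matrices, $X_\omega$ is a regular almost 1-1 extension of a rotation and has
discrete spectrum.
\end{thm}

An admissible measure on $\Scal^\N$ projects to an admissible measure on
$\Mcal^\N$ with the same exponents. So the theorem answers Question \ref{q1} as
well as Question \ref{q2}.

\begin{proof}
The estimate we need is a standard consequence of the Pisot condition (compare
\cite{BD,BST19}). Almost surely one positive block occurs infinitely often. Hence,
for each $n$, the cones $M_{[n,k)}\R_+^d$ shrink to the ray through a positive
probability vector $p_n$, and $M_np_{n+1}$ is a multiple of $p_n$. We define
$\Delta(n,k)$ using these vectors.

The numbers $\lambda_n=\|M_{[0,n)}p_n\|$ are nondecreasing, because
$\lambda_{n+1}=\lambda_n\|M_np_{n+1}\|$. For a small $\epsilon>0$, the times $n$ at
which all entries of $p_n$ exceed $\epsilon$ have positive density, by the ergodic
theorem. At these times $\lambda_n\ge\epsilon\|M_{[0,n)}\|$. The ratios of
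consecutive such times tend to $1$, so $\frac1n\log\lambda_n\to\theta_1$.

The Euclidean distance from $v$ to $\R w$ equals $\|v\wedge w\|_2/\|w\|_2$. Taking
$v=M_{[0,n)}\be_a$ and $w=M_{[0,n)}p_n$, we obtain
$$
\Delta(0,n)\le\mathrm{const}\cdot
\frac{s_1(M_{[0,n)})\,s_2(M_{[0,n)})}{\lambda_n}=\exp\bigl(n\theta_2+o(n)\bigr).
$$
Integrability gives $\log\|M_n\|=o(n)$. So, almost surely, the series
$\sum_n\Delta(0,n)\|M_n\|$ converges and $0$ is a $C$-Pisot time for all large $C$.
For some fixed $C$ this event has positive probability. By the ergodic theorem the
$C$-Pisot times then have positive density almost surely.
\end{proof}

The Pisot condition can itself be read off from the subshifts. Recall that
$X_\omega$ is \emph{balanced}, with \emph{frequency vector} $p$, if
$\ab(w)-|w|\,p$ is bounded for $w\in\Lcal_0$, where $|w|$ is the length of $w$.

\begin{thm}\label{converse}
For an admissible measure $\nu$ on $\Scal^\N$ the following are equivalent:
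\begin{enumerate}
\item $\theta_2<0$;
\item almost surely, $X_\omega$ is balanced and has an irrational frequency vector.
\end{enumerate}
In particular, \textup{(2)} implies that almost every $X_\omega$ is a regular
almost 1-1 extension of its maximal equicontinuous factor.
\end{thm}

\begin{proof}
$(1)\Rightarrow(2)$: We have just seen that $0$ is almost surely a Pisot time.
Apply Lemma \ref{est}(a) and (d).

$(2)\Rightarrow(1)$: Define $p_n$ and $\Delta$ as in the preceding proof. Then
$p_n$ is the frequency vector of $X_n$, and
$\Delta(m,k)\le\Delta(m,n)\Delta(n,k)$ for $m\le n\le k$. The Gottschalk--Hedlund
theorem gives a continuous $\Phi:X_\omega\to\R^d$ with
$\Phi(Tx)-\Phi(x)=\be_{x_0}-p_0$.

Call $w$ a \emph{return word} of level $n$ if $bwa\in\Lcal_n$, where $a$ is the
first and $b$ is the last letter of $w$. Let $N$ be the length of
$\sigma_{[0,n)}(w)$. There is a point $x\in X_\omega$ with
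$x_{[0,N)}=\sigma_{[0,n)}(w)$ such that both $x$ and $T^Nx$ read
$\sigma_{[0,n)}(b)$ to the left of the origin and $\sigma_{[0,n)}(a)$ to the right
of it. By the uniform continuity of $\Phi$,
$$
\|M_{[0,n)}\ab(w)-Np_0\|=\|\Phi(T^Nx)-\Phi(x)\|\le\epsilon_n,
$$
where $\epsilon_n=\epsilon_n(\omega)\to0$ does not depend on $w$.

By minimality there are arbitrarily long return words of level $n$, and their
letter frequencies tend to the irrational vector $p_n$. So the vectors $\ab(w)$
span $\R^d$. Choose $R$ such that the set $U$ of those $\omega$ which have $d$
return words of level $0$ and of length at most $R$, with independent vectors, has
positive measure. If $\Sigma^n\omega\in U$, then
$\Delta(0,n)\le\mathrm{const}(R,d)\cdot\epsilon_n$. Therefore there are a set
$U'\subset U$ of positive measure and an integer $L\ge1$ such that
$$
\omega\in U',\quad n\ge L,\quad\Sigma^n\omega\in U\ \implies\
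\Delta(0,n)\le\tfrac12 .
$$
Let $n_j$ be the time of the $jL$-th visit of a typical $\omega$ to $U'$. Then
$\Delta(0,n_j)=O(2^{-j})$, and $n_j/j\to L/\nu(U')$. The matrix $M_{[0,n)}$ is
within $\Delta(0,n)$ of a matrix of rank at most one, so
$s_2(M_{[0,n)})\le\mathrm{const}\cdot\Delta(0,n)$. Hence $\theta_2<0$.
\end{proof}

\section{Rauzy fractals, examples and related results}

We begin with the geometric form of the conjecture. Let $H\subset\R^d$ be the
hyperplane of vectors with coordinate sum zero, and let $H_\Z=H\cap\Z^d$. In the
situation of Theorem \ref{main} the system $X_\omega$ is balanced. This follows
from Lemma \ref{est}(d), since each word of $\Lcal_0$ is the image of a word of
$\Lcal_n$, up to bounded pieces at its ends. So there is a continuous map
$\Phi:X_\omega\to H$ with $\Phi(Tx)-\Phi(x)=\be_{x_0}-p$. Up to a common
translation, the compact sets
$$
R_a=\Phi(\{x:x_0=a\})\qquad(a\in\Acal)
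$$
are the pieces of the \emph{Rauzy fractal} of $\omega$ (see \cite{BST19}).

\begin{cor}
In the situation of Theorem \ref{main}, suppose that $|\det M_n|=1$ for all $n$.
Then the maximal equicontinuous factor of $X_\omega$ is the translation by
$\be_1-p$ on the torus $H/H_\Z$. The sets $R_a+q$, $a\in\Acal$, $q\in H_\Z$, cover
$H$, and any two of them meet in a set of Lebesgue measure zero.
\end{cor}

\begin{proof}
The map $\Phi\bmod H_\Z$ intertwines $T$ with this translation. The translation is
minimal because $p$ is irrational, so the map is onto, and the sets cover $H$. The
eigenvalues of the translation correspond to the group generated by the entries of
$p$, and by unimodularity this group is $E$. Thus the torus is the maximal
equicontinuous factor. If $\Phi(x)+q=\Phi(y)+q'$ with $(x_0,q)\ne(y_0,q')$, then
$x$ and $y$ are distinct points of one fiber. By Theorem \ref{main}, such fibers
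lie over a null set.
\end{proof}

Here are some cases to which our results apply.

\smallskip
Let $M\in\Mcal$ be a primitive matrix all of whose eigenvalues, other than the
Perron--Frobenius one, have modulus less than $1$. For the constant sequence
$M_n=M$ all times are $C$-Pisot, for a large $C$. Hence every sequence of
substitutions with the matrix $M$, as in \cite{AMS}, generates a model of the same
rotation. The case of a constant directive sequence is the assertion of the Pisot
substitution conjecture.

On two letters, let the $M_n$ be chosen arbitrarily from a finite set of positive
matrices with determinant $\pm1$. The wedge product estimate in the proof of
Theorem \ref{metric} gives $\Delta(n,k)=O(2^{n-k})$, and again all times are
$C$-Pisot.

The Pisot condition is known for the continued fraction algorithms of Brun
($d=3,4$), Jacobi--Perron ($d=3$), Cassaigne--Selmer ($d=3$) and Arnoux--Rauzy,
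with the measures considered in \cite{BST23}. There, discrete spectrum is proved
for particular substitutions attached to each algorithm. By Theorem \ref{metric} it
holds for all substitutions with the same matrices, and the order of the letters
may be chosen anew at every step.

\smallskip
Finally, Downarowicz and Kasjan \cite[Theorem 4.1]{DK} showed that the conclusion
of Sarnak's conjecture passes to isomorphic extensions, and it holds for rotations.
So, for every system covered by Theorem \ref{main}, every $x\in X_\omega$ and every
continuous function $f$, the sequence $f(T^nx)$ is uncorrelated with the M\"obius
function.

\begin{rmk}
The $S$-adic Pisot conjecture has also been considered for individual directive
sequences, with balance in the role of the Pisot condition. We make no claim about
an individual sequence whose $C$-Pisot times have Banach density zero for every
$C$. Positive density is what provides the invariant measure needed in Lemma
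\ref{coal}.
\end{rmk}

\end{document}
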